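\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dds}{\frac{\mathrm d}{\mathrm ds}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\pp}{{}^\perp}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}

\title{Global smooth solutions and asymptotic behavior of the two-dimensional Vlasov-Poisson-Landau equation with a strong external magnetic field}
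\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a plasma with Coulomb collisions, described by the Vlasov-Poisson-Landau (VPL) system on $\T^2\times\R^3$, in a uniform magnetic field. The Larmor radius and the mean free path are of the same small order $\eps$. We prove that every smooth, neutral, current-free initial density, however large and far from equilibrium, generates a global smooth solution when $\eps$ is small enough. This solution relaxes to a Maxwellian. After an initial layer it is described for all times, with an error $O(\eps)$, by a nonlinear equation for the conduction of heat across the field. Without neutrality, the solution stays smooth on any bounded interval of the drift time scale, and the limit couples the heat equation to the incompressible Euler equation. The proof combines a modulated energy with regularity estimates at the Larmor scale.
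\end{abstract}

\paragraph{Keywords:} Vlasov-Poisson-Landau equations, Global regularity, Guiding center approximation, Modulated energy.

\paragraph{AMS classification:} 35Q83, 35Q20, 35B25, 82D10

\section{Introduction}

Let $f=f(t,x,v)$ be the density of identical charged particles moving over a uniform neutralizing background, in an external magnetic field directed along $e_3$. Nothing depends on the coordinate along the field, so that $x\in\T^2=\R^2/\mathbb Z^2$ while $v\in\R^3$. Plane vectors are identified with vectors orthogonal to $e_3$, and $\pp v=v\wedge e_3=(v_2,-v_1,0)$. The particles interact through their mean electric field and through Coulomb collisions, given by the Landau operator
\[
Q(g,f)=\Div_v\int_{\R^3}a(v-v')\{g(v')\nabla f(v)-f(v)\nabla g(v')\}\dd v',\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\]
We suppose that the Larmor radius and the mean free path are both of order $\eps$. Motion across the field then takes a time of order $1/\eps$, which we use as time unit. The VPL system reads
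\begin{align}
&\eps\partial_tf^\eps+v\cdot\nabla_xf^\eps+\Big(E[f^\eps]+\frac\omega\eps\pp v\Big)\cdot\nabla_vf^\eps=\frac1\eps Q(f^\eps,f^\eps),\label{VPL}\\
&E[f^\eps]=-\nabla_x\Phi^\eps,\qquad-\Delta_x\Phi^\eps=\int_{\R^3}f^\eps\dd v-1,\qquad f^\eps(0)=f_\ini.\label{Poi}
\end{align}
The number $\omega>0$ compares the cyclotron frequency with the collision frequency. It is arbitrary but fixed.

The existence of global smooth solutions for large data is a basic open question for the inhomogeneous Landau equation. Such solutions are known near a global Maxwellian \cite{Guo02,Guo12,CM,CLN}, and near vacuum for some potentials \cite{Luk}. For large data, Guillen and Silvestre \cite{GS} settled the space homogeneous case, and smoothness is known conditionally on pointwise bounds \cite{HS}. Small mean free paths do not remove the difficulty. For $\omega=0$ they lead to compressible Euler equations, and the convergence theorems \cite{Caf,DYY,OWX} stop when the fluid solution becomes singular. For very hard potentials, the Landau equation itself can blow up \cite{BCGJVY}.

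Without collisions, the strong magnetic field limit leads to the incompressible Euler equation \cite{GSR,Bre,SR}; see \cite{FR} for general external fields. With collisions, the rigorous results concern the linear Fokker-Planck operator, which models a bath at a prescribed temperature \cite{Her,HR}. Our starting point is the work of Bostan and Vu \cite{BV} on that model. They obtain a guiding center equation in a non-uniform field, on bounded time intervals, for data close to a local Maxwellian with the temperature of the bath. Their limit conserves the free energy, so it does not describe the loss of confinement. For true Coulomb collisions the temperature is an unknown, and physics predicts that heat diffuses across the field, with the conductivities of Braginskii \cite{Bra}; see also the formal analysis in \cite{NP}.

We show that the magnetic field prevents the formation of singularities for a class of large data, and that this prediction then holds for all times. Write $M_{n,T}=n(2\pi T)^{-3/2}e^{-|v|^2/2T}$. The limit of $f^\eps$ is $M_{n(t,x),T(t,x)}$, where
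\begin{align}
&\partial_tn+\frac{\pp E}\omega\cdot\nabla_xn=0,\qquad E=-\nabla_x\Phi,\qquad-\Delta_x\Phi=n-1,\label{Limn}\\
&\frac32n\Big(\partial_tT+\frac{\pp E}\omega\cdot\nabla_xT\Big)=\Div_x\Big[\kappa_\perp\nabla_xT+\Big(\kappa_\wedge-\frac{5nT}{2\omega}\Big)\pp\nabla_xT\Big],\label{LimT}\\
&n(0)=n_\ini=\int_{\R^3}f_\ini\dd v,\qquad T(0)=T_\ini=\frac1{3n_\ini}\int_{\R^3}|v|^2f_\ini\dd v.\label{LimI}
\end{align}
The conductivities $\kappa_\perp(n,T)>0$ and $\kappa_\wedge(n,T)$ are defined in terms of $M=M_{n,T}$ and of the linearized operator $L_Mg=Q(M,g)+Q(g,M)$ by
\begin{equation}\label{kappa}
\kappa_\perp+i\kappa_\wedge=\int_0^\infty e^{i\omega\sigma}\int_{\R^3}\beta_1\,e^{\sigma L_M}(\beta_1M)\dd v\dd\sigma,\qquad\beta=v\Big(\frac{|v|^2}{2T}-\frac52\Big).
\end{equation}

Let $\jv=(1+|v|^2)^{1/2}$, and let $\cS$ be the space of smooth functions which decrease rapidly in $v$ with all their derivatives. A smooth solution is a nonnegative solution which is $C^\infty$ in time with values in $\cS$. We assume
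\begin{enumerate}
\item[H1)] $f_\ini\in\cS$ and $0\le f_\ini\le C\exp(-|v|^2/C)$ for some $C$,
\item[H2)] $n_\ini>0$ on $\T^2$ and $\int_{\T^2}n_\ini\dd x=1$,
\item[H3)] $\int_{\R^3}vf_\ini(x,v)\dd v=0$ for all $x$.
\end{enumerate}
Our main result concerns a plasma which is initially neutral.

\begin{thm}\label{Main}
Assume H1, H2, H3 and $n_\ini\equiv1$. There is $\eps_0>0$ such that, for $0<\eps\le\eps_0$, the system \eqref{VPL}, \eqref{Poi} has a unique global smooth solution. Let $T$ solve
\begin{equation}\label{heat}
\frac32\partial_tT=\Div_x(\kappa_\perp(1,T)\nabla_xT),\qquad T(0)=T_\ini.
\end{equation}
For every $p$ there is $C_p$, independent of $\eps$, such that
\[
\|f^\eps(t)-M_{1,T(t)}\|_{L^2(\T^2\times\R^3)}\le C_p\big(\eps+(1+t/\eps^2)^{-p}\big)\qquad\text{for all }t\ge0.
\]
For each $\eps$, $f^\eps(t)$ converges in $\cS$ to $M_{1,T_\infty}$, with $T_\infty=\int T_\ini\dd x$, faster than any power of $1/t$.
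\end{thm}

No smallness is assumed. The velocity profile at each point and the variations of the temperature are arbitrary. We know of no earlier global regularity theorem for the VPL system with such data and strong collisions. When the charge is arbitrary too, we obtain the following.

\begin{thm}\label{Second}
Assume H1, H2, H3, and let $t_*>0$. The system \eqref{Limn}--\eqref{LimI} has a unique global smooth solution. For $\eps$ small enough, \eqref{VPL}, \eqref{Poi} has a unique smooth solution on $[0,t_*]$, and for all $p,q$
\[
|f^\eps-M_{n,T}|\le C_{p,q}\big(\eps+(1+t/\eps^2)^{-p}\big)\jv^{-q}\qquad\text{on }[0,t_*]\times\T^2\times\R^3.
\]
If $u^\eps$ is the mean velocity of $f^\eps$, then, locally uniformly in $]0,t_*]\times\T^2$,
\[
\frac1{2\eps}\int_{\R^3}(v-u^\eps)|v-u^\eps|^2f^\eps\dd v=-\kappa_\perp\nabla_xT-\kappa_\wedge\pp\nabla_xT+O(\eps).
\]
\end{thm}

\begin{remark}
These theorems do not contain that of \cite{BV}, where the field is not uniform and $\eps$ multiplies neither the mean free path nor the collision time. We do not treat initial currents of order one, and we do not prove global existence when $n_\ini$ is not constant.
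\end{remark}

The proof has two stages. First we follow the solution up to $t\sim\ln(1/\eps)$, by comparing it with an expansion of high order. At that time heat conduction has made the relative entropy smaller than $\eps^3$. This is much less than $\eps^2$, the area of a Larmor disc, so no such disc can be far from equilibrium at any later time. In the second stage we turn this observation into a pointwise bound, and we control the fast particles, which the electric field could accelerate indefinitely.

The overall scheme resembles that of Babin, Mahalov and Nicolaenko \cite{BMN} for rotating fluids. Expansions of high order, initial layers and filtering of oscillations go back to \cite{Caf,Lac,Sch}. Our weight, a Maxwellian with a small polynomial tail, replaces the splittings of \cite{Caf,CM}. Deducing pointwise smallness from entropy and conditional regularity is an idea used in \cite{Guo10,SS}, and in spirit in \cite{AEP}. The decay of the entropy follows the method of \cite{DV,TV}.

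Section 2 gives local existence and a regularity estimate. Section 3 contains a priori bounds which are valid for all times. We derive the limit model in Section 4, and solve it together with its correctors in Section 5. The theorems are proved in Section 6. Appendix A deals with the homogeneous Landau equation and its linearization.

\section{Existence of smooth solutions of the VPL equations}

We mostly work with the collision time $s=t/\eps^2$, and we drop the superscript $\eps\le1$. Put $n[g]=\int g\dd v$, $J[g]=\int vg\dd v$ and $E[g]=\nabla_x\Delta_x^{-1}(n[g]-\int n[g]\dd x)$. The system becomes
\begin{equation}\label{VPLs}
\cV_ff=Q(f,f),\qquad\cV_f=\partial_s+\eps v\cdot\nabla_x+(\eps E[f]+\omega\pp v)\cdot\nabla_v.
\end{equation}
The collision invariants are the linear combinations of $1,v,|v|^2$. We write $\Pi g=\int(1,v,|v|^2)g\dd v$ and $L_Fg=Q(F,g)+Q(g,F)$, so that $\Pi L_Fg=0$.

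\paragraph{Norms.} Let $\partial$ stand for any of $\eps\partial_{x_a},\partial_{v_i}$. We denote by $\|g\|_{k,q}$ the $L^2(\T^2\times\R^3)$ norm of $\jv^qg$ and of its derivatives $\partial^\alpha$ up to order $k$, using the Fourier transform if $k$ is not an integer. The corresponding supremum norm is $|g|_{k,q}$. In the variable $X=x/\eps$ these are the usual norms on a torus of side $1/\eps$, the first one being multiplied by $\eps$. Hence the Gagliardo-Nirenberg inequalities hold uniformly in $\eps$, and so do
\begin{equation}\label{interp}
|g|_{k,q}\le C\eps^{-1}\|g\|_{k+3,q},\qquad\|g\|_{\theta k,(1-\theta)q_0+\theta q_1}\le C\|g\|_{0,q_0}^{1-\theta}\|g\|_{k,q_1}^\theta.
\end{equation}
The second inequality also holds for supremum norms of integer order. It implies that for all $k$ there is $q_k$ such that, for all $\eta>0$,
\begin{equation}\label{absorb}
\|g\|_{k,4}^2\le\eta\|g\|_{k+1/3,-3}^2+C_\eta\|g\|_{0,q_k}^2.
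\end{equation}

\paragraph{The collision operator.} With $A_g=a*g$ and $b_g=\Div_vA_g=-2(z|z|^{-3})*g$, we have
\begin{equation}\label{Qform}
Q(g,f)=\Div_v(A_g\nabla f-b_gf)=A_g:\nabla^2f+8\pi gf,\qquad\|A_g\|_{L^\infty}+\|b_g\|_{L^6}\le C\|g\|_{L^1\cap L^2}.
\end{equation}
If $|g|\le\jv^{-6}$, then $A_g$ and $b_g$ are bounded. Splitting the integrals at $|v'|=|v|/2$, and using $a(v-v')v\cdot v=a(v-v')v'\cdot v'$, we find for large $v$
\begin{equation}\label{asym}
\operatorname{tr}A_g=\frac{2n[g]}{|v|}+O(|v|^{-2}),\qquad b_g\cdot v=-\frac{2n[g]}{|v|}+O(|v|^{-2}),\qquad A_{|g|}v\cdot v=O(|v|^{-1}).
\end{equation}
For $m=\jv^{-k}$, this gives the first of the following formulas. The second is an integration by parts.
\begin{align}
Q(g,m)&=\big(-2k\,n[g]\jv^{-3}+O(\jv^{-4})\big)m,\label{Qm}\\
\int hQ(g,mh)\dd v&=-\int mA_g\nabla h\cdot\nabla h\dd v+\frac12\int h^2Q(g,m)\dd v.\label{ident}
\end{align}
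Recall also that $A_f\ge c\jv^{-3}I$ for $f\ge0$, where $c>0$ depends only on upper and lower bounds for the mass and on upper bounds for the energy and the entropy \cite{Des}. This applies in particular under the condition
\begin{equation}\tag{$B_K$}
f\ge0,\qquad n[f]\ge1/K,\qquad|f|_{1,6}\le K.
\end{equation}

\begin{lemma}\label{Tame}
Let $f$ satisfy $(B_K)$ and let $\cV_fg=Q(f,g)+S$, all functions being smooth with values in $\cS$. Then
\begin{equation}\label{crude}
\dds\|g\|_{0,q}^2\le C\|g\|_{0,q}^2+\|S\|_{0,q}^2.
\end{equation}
For every integer $k\ge1$ there is a quadratic form $\cE_k(g)$, equivalent to $\|g\|_{k,0}^2$, such that
\begin{equation}\label{tame}
\dds\cE_k(g)+c\|g\|_{k+1/3,-3}^2\le CZ^2,\qquad Z=\|g\|_{k,4}+|g|_{1,4}\|f\|_{k,2}+\|S\|_{k,0}.
\end{equation}
The constants depend only on $K,k,q,\omega$.
\end{lemma}

\begin{proof}
Estimate \eqref{crude} follows from \eqref{Qm}, \eqref{ident} with $m=\jv^{-2q}$ and $h=g/m$. For \eqref{tame}, let $u=\partial^\alpha g$ with $|\alpha|\le k$. Then
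\[
(\partial_s+v\cdot\nabla_X+\omega\pp v\cdot\nabla_v)u=\Div_v(A_f\nabla_vu+G)+G_0,
\]
where $G=[\partial^\alpha,A_f]\nabla_vg-\partial^\alpha((b_f+\eps E[f])g)$ and $\|G_0\|_{0,0}\le CZ$. The function $U=\jv^{-2}(A_f,b_f,\eps E[f])$ satisfies $|U|_{1,0}\le C$ and, by \eqref{Qform}, $\|U\|_{k,0}\le C\|f\|_{k,2}$. Now $\jv^{3/2}G$ is a sum, with bounded coefficients, of products of derivatives of $U$ and of $\jv^{7/2}g$. Each factor has order at most $k$, and the total order is at most $k+1$. The Gagliardo-Nirenberg inequalities give $\|G\|_{0,3/2}\le CZ$. Therefore
\begin{equation}\label{energyu}
\dds\|u\|_{0,0}^2+c\|\nabla_vu\|_{0,-3/2}^2\le CZ^2.
\end{equation}

It remains to gain a third of a derivative in $X$, as in \cite{Bou}. The function $w=\jv^{-3}u$ solves $(\partial_s+v\cdot\nabla_X)w=\Div_vG'+G_0'$, where $G',G_0',w,\nabla_vw$ are bounded in $L^2$ by $C(Z+\|\nabla_vu\|_{0,-3/2})$. Let $(\xi,\eta)$ be the Fourier variables of $(X,v)$ and
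\[
\psi=\frac{\xi\cdot\eta}{\langle\xi\rangle(\langle\xi\rangle^{2/3}+|\eta|^2)^{1/2}},\qquad\text{so that}\quad|\psi|\le1,\quad\xi\cdot\nabla_\eta\psi\ge\frac{|\xi|^2\langle\xi\rangle^{-1/3}}{(\langle\xi\rangle^{2/3}+|\eta|^2)^{3/2}}.
\]
Distinguishing whether $|\eta|\le\langle\xi\rangle^{1/3}$ or not, we get $\langle\xi\rangle^{2/3}\le C(\xi\cdot\nabla_\eta\psi+\langle\eta\rangle^2)$. The transport operator becomes $\partial_s-\xi\cdot\nabla_\eta$, hence
\[
\dds(\psi\hat w,\hat w)+c\|w\|_{1/3,0}^2\le C(Z^2+\|\nabla_vu\|_{0,-3/2}^2).
\]
We add a small multiple of this inequality to \eqref{energyu} and sum over $\alpha$.
\end{proof}

Differences of solutions will be estimated by \eqref{crude} and by the following consequence of \eqref{Qform}:
\begin{equation}\label{lower}
\|Q(r,F)\|_{0,q}+\|E[r]\cdot\nabla_vF\|_{0,q}\le C|F|_{2,q+2}\|r\|_{0,2}.
\end{equation}

\begin{thm}\label{Local}
Let $f_\ini\in\cS$ be nonnegative with $n_\ini>0$. Then \eqref{VPLs} has a unique maximal smooth solution. If it satisfies $(B_K)$ on $[0,s_1[$, then, with $C$ independent of $\eps$ and $s_1$,
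\begin{equation}\label{reg}
\|f(s)\|_{k,0}\le C\|f_\ini\|_{k,0}+C\sup_{\sigma\le s}\|f(\sigma)\|_{0,q_k},\qquad s<s_1,
\end{equation}
and it extends beyond $s_1$ if $s_1$ is finite.
\end{thm}

\begin{proof}
Fix $\eps$, and $K$ such that $f_\ini$ satisfies $(B_{K/2})$. Set $f^0=f_\ini$ and solve $\cV_{f^i}f^{i+1}=Q(f^i,f^{i+1})$ with datum $f_\ini$. This linear degenerate parabolic equation has smooth coefficients with bounded derivatives, so it has a nonnegative solution with values in $\cS$. As long as $s\le1$ and the iterates satisfy $(B_K)$, the norms $\|f^i\|_{0,q}$ are bounded by \eqref{crude}. Put $Y_i=\int_0^s\|f^i\|_{k+1/3,-3}^2$. From \eqref{tame} and \eqref{absorb} we get
\[
\cE_k(f^{i+1}(s))+cY_{i+1}\le C+\tfrac c2Y_i.
\]
Thus the iterates, and their time derivatives, are bounded in $\cS$. It follows that $(B_K)$ persists during a time independent of $i$. By \eqref{crude} and \eqref{lower} the sequence is Cauchy for $\|\cdot\|_{0,2}$, hence in $\cS$. The same estimate gives uniqueness.

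For a solution satisfying $(B_K)$, \eqref{tame} and \eqref{absorb} give $\dds\cE_k(f)+\cE_k(f)\le C\|f\|_{0,q_k}^2$, whence \eqref{reg}. Together with \eqref{crude}, this bounds $f$ in $\cS$ on bounded intervals and allows the continuation.
\end{proof}

\section{A priori estimates}

Here $f$ is a smooth solution with a datum satisfying H1, H2, H3. Define $T_\infty$ by $3T_\infty=\iint|v|^2f_\ini+\int|E[f_\ini]|^2$, and put $M_\infty=M_{1,T_\infty}$ and
\[
H(s)=\iint\Big(f\ln\frac f{M_\infty}-f+M_\infty\Big)\dd v\dd x+\frac1{2T_\infty}\int|E[f]|^2\dd x.
\]
The entropy dissipation is $D(f)=-\int Q(f,f)\ln f\dd v\ge0$.

\begin{pro}\label{Cons}
We have $\iint f=1$, $\iint vf=0$, $\iint|v|^2f+\int|E[f]|^2=3T_\infty$ and $H'=-\int D(f)\dd x$. Under $(B_K)$,
\begin{equation}\label{Hell}
c\|f-M_\infty\|_{0,0}^2\le H\le C\|\sqrt f-\sqrt{M_\infty}\|_{0,1}^2+C\|E[f]\|_{L^2}^2.
\end{equation}
\end{pro}

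\begin{proof}
The balances follow by testing \eqref{VPLs} with $1$, $v$, $|v|^2$ and $\ln(f+\eta)$, with $\eta\searrow0$. Since $\int n[f]E[f]\dd x=0$, the total momentum only rotates, so it remains zero. For \eqref{Hell}, use
\[
(\sqrt z-1)^2\le z\ln z-z+1\le C(\sqrt z-1)^2(1+\ln^+z)
\]
with $z=f/M_\infty$, and $f\le K$.
\end{proof}

The collisional drag on a particle decays like $|v|^{-2}$, so it does not compensate the electric force at large speeds. The next proof shows that very few particles reach such speeds before the time $\eps^{-11}$. Afterwards we rely on the decay of the field. We say that $(C_K)$ holds on $[0,s_1[$ if $(B_K)$ holds there and if, in the case $s_1>\eps^{-11}$,
\[
\int_{\eps^{-11}}^{s_1}\|E[f]\|_{L^\infty}\dd s\le1.
\]
In the rest of this section $\eps\le\eps_0(K)$, the constants are independent of $\eps$ and $s_1$, and $\Lambda=(1+s)/\eps$.

\begin{pro}\label{Subpol}
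Under $(C_K)$, for all $i,k,q$ and all $\theta>0$, we have $|\partial_s^if(s)|_{k,q}\le C\Lambda^\theta$ on $[0,s_1[$.
\end{pro}

\begin{proof}
We first show that, for all $q\ge1$,
\begin{equation}\label{mom}
\iint\jv^qf(s)\dd v\dd x\le C_q(1+s).
\end{equation}
Let $\chi$ be a function of $w=\jv$ with $\chi'\ge0$ and $\chi''\le C\chi'/w$. We have
\[
\dds\iint\chi f=\iint f\,\big(A_f:\nabla^2\chi+2b_f\cdot\nabla\chi+\eps E[f]\cdot\nabla\chi\big).
\]
By \eqref{asym}, there is $w_0$ such that, for $w\ge w_0$, the bracket is at most
\begin{equation}\label{drag}
\chi'\,\big(-2n[f]w^{-2}+Cw^{-3}+\eps|E[f]|\big)\le\chi'\,\big(-K^{-1}w^{-2}+\eps|E[f]|\big).
\end{equation}
Put $\rho=\eps^{-1/4}$. The right hand side is nonpositive for $w\le3\rho$ if $\eps\le\eps_0(K)$. Let $\zeta$ be smooth, concave and nondecreasing, with $\zeta(z)=z$ on $[0,1]$ and $\zeta$ constant on $[3,\infty[$. For $1\le\bar s\le\eps^{-11}=\rho^{44}$ we choose
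\[
\chi=\big(\rho\,\zeta(w/\rho)\big)^{44q}(1+w/\bar s)^q.
\]
Then $w^q\le\chi\le(2w)^{45q}$. Also $\chi''\le C_q\chi'/w$, because $\zeta''\le0$ and $z\zeta'\le\zeta$. Finally $\chi'\le q\chi/\bar s$ for $w\ge3\rho$. Hence
\[
\dds\iint\chi f\le C+\frac C{\bar s}\iint\chi f,
\]
and $\iint\chi f\le C\bar s$ for $s\le\bar s$. This proves \eqref{mom} for $s\le\eps^{-11}$. For later times we take $\chi=w^q$ in \eqref{drag}. We obtain $\dds\iint w^qf\le C+q\|E[f]\|_{L^\infty}\iint w^qf$, and we conclude by $(C_K)$.

Since $f\le K$, \eqref{mom} gives $\|f\|_{0,q}\le C(1+s)^{1/2}$. By \eqref{reg} and \eqref{interp}, $|f|_{k,q}\le C\Lambda$ for all $k,q$. The exponent does not depend on $k,q$, so interpolation with $|f|_{0,0}\le K$ improves this to $C\Lambda^\theta$. The equation then bounds the time derivatives.
\end{proof}

We shall use the following inequality of Carrapatoso, Desvillettes and He \cite[Theorem 1]{CDH}. Let $f\ge0$ have the same mass, momentum and energy as the Maxwellian $M_f=M_{1,1}$, and let $\int f\ln f\le\bar H$. Then
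\begin{equation}\label{CDH}
\int\Big|\nabla_v\sqrt{f/M_f}\Big|^2M_f\jv^{-3}\dd v\le C(\bar H)\Big(\int\jv^5f\dd v\Big)D(f).
\end{equation}
By translation and scaling, \eqref{CDH} holds for the Maxwellian $M_f$ associated with $f$, uniformly when its parameters lie in a compact set.

\begin{pro}\label{Decay}
Under $(C_K)$, for all $p\ge1$, we have $H(s)\le C_p\eps^{-5(p+2)}s^{-p}$ for $1\le s<s_1$.
\end{pro}

\begin{proof}
Let $I=[s-1,s]$ and $\mu^2=H(s-1)-H(s)=\int_I\int D(f)\le C$. We say that a quantity is $O_a$ if, for every $\theta\in]0,1[$, its $L^2$ norm over $I\times\T^2$ (and $\R^3$, if it depends on $v$) is at most $C_\theta\eps^{-a}\Lambda^\theta\mu^{1-\theta}$.

In this proof $n,u,T$ denote the density, mean velocity and temperature of $f$. By $(B_K)$, the functions $n,1/n,u,T,1/T$ are bounded. By Proposition \ref{Subpol}, all derivatives in $(s,X,v)$ of $n,u,T$ and $g=f-M_f$ are $O(\Lambda^\theta)$, with any weight in the case of $g$. By interpolation, if one of these functions is $O_a$, so are its derivatives, with any weight.

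\emph{Step 1: Distance to the local Maxwellian.} We apply \eqref{CDH} and the Gaussian Poincar\'e inequality on the ball $|v|\le\rho$, whose constant does not depend on $\rho\ge1$. For some bounded number $\lambda\ge0$ we obtain
\[
\|\sqrt f-\lambda\sqrt{M_f}\|_{L^2_v}^2\le C\Lambda^\theta\big(\rho^3D(f)+\rho^{-q}\big).
\]
Since $f$ and $M_f$ have the same mass, we may replace $\lambda$ by $1$. We integrate and optimize in $\rho$, with $q$ large. Thus $\sqrt f-\sqrt{M_f}$ is $O_0$, and so is $g$.

\emph{Step 2: The hydrodynamic fields.} We deduce that $\cV_fM_f=-\cV_fg+Q(f,g)+Q(g,M_f)$ is $O_0$. With $z=v-u$ and $\mathrm d=\partial_s+u\cdot\nabla_X$,
\[
\frac{\cV_fM_f}{M_f}=(\mathrm d+z\cdot\nabla_X)\ln\frac n{T^{3/2}}+\frac{|z|^2}{2T^2}(\mathrm d+z\cdot\nabla_X)T+\frac zT\cdot\big(\mathrm du+(z\cdot\nabla_X)u-\eps E[f]-\omega\pp u\big).
\]
Restricting to $|z|\le1$, we see that each coefficient of this polynomial is $O_0$. The cubic terms show that $\nabla_XT$ is $O_0$. The coefficient of $z_3^2$ shows that $\mathrm dT$ is $O_0$. The other quadratic terms then show that the symmetric part of $\nabla_Xu$ is $O_0$, including $\nabla_Xu_3$.

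Put $\bar T=\int nT\dd x$. By Korn's and Poincar\'e's inequalities on $\T^2$, and since $\int nu\dd x=0$, both $u$ and $T-\bar T$ are $O_1$. Hence $\mathrm du$ is $O_1$, and the linear terms show that $T\nabla_X\ln n-\eps E[f]$ is $O_1$. As $\nabla_X\ln n$ is bounded, $\bar T\nabla_x\ln n-E[f]$ is $O_2$. By Poisson's equation,
\[
\|\bar T\nabla_x\ln n-E[f]\|_{L^2}^2\ge\|E[f]\|_{L^2}^2+2\bar T\int(n-1)\ln n\dd x.
\]
So $E[f]$ and $n-1$ are $O_2$. By the conservation of energy, $\bar T-T_\infty$ is $O_2$ too.

\emph{Step 3: Conclusion.} It follows that $\sqrt f-\sqrt{M_\infty}$ is $O_2$. By H\"older's inequality and the bounds on the moments, the same holds after multiplication by $\jv$. Since $H(s)\le\int_IH$, \eqref{Hell} yields, for every $\theta\in]0,1[$,
\[
H(s)\le C_\theta\,\eps^{-5}s^\theta\big(H(s-1)-H(s)\big)^{1-\theta}.
\]
Take $\theta=1/(p+2)$, raise to the power $1/(1-\theta)$, and sum over the integers $s\in]i,2i]$. The numbers $z_i=i^pH(i)$ satisfy $z_{2i}^{p+2}\le C\eps^{-5(p+2)}z_i^{p+1}$. They are therefore at most $C\eps^{-5(p+2)}$ along the powers of $2$, and we conclude by the monotonicity of $H$.
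\end{proof}

\section{Formal derivation of the limit model}

Let $R_s$ be the rotation defined by $\dds R_sv=\omega\pp R_sv$, $R_0=I$. The function $g(s,x,v)=f(s,x,R_sv)$ solves
\[
\partial_sg+\eps\cT(g)=Q(g,g),\qquad\cT(g)=R_sv\cdot\nabla_xg+R_{-s}E[g]\cdot\nabla_vg.
\]
Since $\nabla_x$ and $E[g]$ are plane vectors, the coefficients of $\cT$ contain only the harmonics $e^{\pm i\omega s}$. We look for $g=\sum\eps^jg_j(t,s,x,v)$ with $t=\eps^2s$. This gives $\partial_sg_0=Q(g_0,g_0)$ and, for $j\ge1$, with $g_{-1}=0$,
\begin{equation}\label{hier}
\partial_sg_j-L_{g_0}g_j=S_j:=-\partial_tg_{j-2}-\cT_{j-1}+\sum_{0<i<j}Q(g_i,g_{j-i}),
\end{equation}
where $\cT_j=R_sv\cdot\nabla_xg_j+\sum_{i=0}^jR_{-s}E[g_i]\cdot\nabla_vg_{j-i}$.

Given smooth positive functions $n(t,x)$, $T(t,x)$, put $M=M_{n,T}$. We use two classes of smooth functions of $(t,s,x,v)$, with bounds that are locally uniform in $t$.
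\begin{itemize}
\item $\cL$ consists of the functions on $s\ge0$ whose derivatives are all $O((1+s)^{-p}\jv^{-p})$ for every $p$.
\item $\cP$ consists of the functions which are $2\pi/\omega$-periodic in $s$ and whose derivatives are all $O(M^\vartheta)$ for every $\vartheta<1$.
\end{itemize}
We seek $g_j=\bar g_j+\ell_j$, with $\bar g_j\in\cP$, $\ell_j\in\cL$ and $\bar g_0=M$. The periodic parts solve \eqref{hier} by themselves, with sources $\bar S_j$.

Let $\Av$ denote the average over a period. By Lemma \ref{Periodic}, the equation $\partial_sg-L_Mg=S$ can be solved in $\cP$ exactly when $\Av\Pi S=0$. It then has a unique solution $\cG S$ with $\Av\Pi\cG S=0$. Hence
\begin{equation}\label{solv}
\Av\Pi\bar S_j=0,\qquad\bar g_j=\hat g_j+Mh_j,\qquad\hat g_j=\cG\bar S_j,
\end{equation}
where $h_j(t,x,\cdot)$ is a collision invariant independent of $s$.

\begin{pro}\label{Formal}
The condition $\Av\Pi\bar S_1=0$ always holds. The condition $\Av\Pi\bar S_2=0$ is equivalent to \eqref{Limn}, \eqref{LimT}. The functions $\kappa_\perp,\kappa_\wedge$ are smooth, and $\kappa_\perp>0$.
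\end{pro}

\begin{proof}
The first assertion holds because $\bar S_1=-\cT(M)$ has zero average. Write $E=E[M]$. We have $\hat g_1=f_1(R_sv)$, where
\[
(\omega\pp v\cdot\nabla_v-L_M)f_1=-M\Big\{\frac vT\cdot\Big(\frac{\nabla_x(nT)}n-E\Big)+\beta\cdot\nabla_x\ln T\Big\}.
\]
Since $\Pi(\beta M)=0$, Lemma \ref{Relax} allows us to define $M\chi=\int_0^\infty(e^{\sigma L_M}(\beta M))(R_{-\sigma}v)\dd\sigma$. It depends smoothly on $(n,T)$ and solves $(\omega\pp v\cdot\nabla_v-L_M)(M\chi)=\beta M$. Hence
\[
f_1=M\Big(\frac{u\cdot v}T-\chi\cdot\nabla_x\ln T\Big),\qquad u=\frac1\omega\pp\Big(E-\frac{\nabla_x(nT)}n\Big).
\]
The function $f_1$ is odd in $v$, and $J[f_1]=nu$. As $L_M$ commutes with rotations, \eqref{kappa} gives
\begin{equation}\label{flux}
\mathbf q:=T\int\beta f_1\dd v=-\kappa_\perp\nabla_xT-\kappa_\wedge\pp\nabla_xT.
\end{equation}
Moreover $\kappa_\perp=\int\chi_1\beta_1M=-\int\chi_1L_M(M\chi_1)$. This is positive by \eqref{gap}, since $\chi_1\ne0$ and $\Pi(M\chi_1)=0$.

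The second condition reads $\partial_t\Pi M+\Av\Pi\bar\cT_1=0$, and $h_1$ does not contribute to the average. The momentum component vanishes because $f_1$ is odd. The other two components are
\[
\partial_tn+\Div_x(nu)=0,\qquad\frac32\partial_t(nT)+\Div_x\Big(\frac52nTu+\mathbf q\Big)=nu\cdot E.
\]
The first one is \eqref{Limn}. In the second we substitute
\[
\omega\,nu\cdot E=\pp E\cdot\nabla_x(nT),\qquad\omega\Div_x(nTu)=\pp E\cdot\nabla_x(nT)+\Div_x(nT\,\pp\nabla_xT),
\]
and we obtain \eqref{LimT}.
\end{proof}

\section{Well-posedness of the limit model and of its correctors}

We call the case $n_\ini\equiv1$ the neutral case.

\begin{pro}\label{Limit}
The system \eqref{Limn}--\eqref{LimI} has a unique global smooth solution, and $n,T$ stay between the extreme values of their initial data. In the neutral case $n\equiv1$, $T$ solves \eqref{heat}, and $T-T_\infty$ and all its derivatives are $O(e^{-ct})$.
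\end{pro}

\begin{proof}
Equation \eqref{Limn} is the vorticity form of the two-dimensional Euler equations, which are globally well posed for smooth data \cite{MB}. Once $n$ is known, \eqref{LimT} takes the form
\[
\partial_tT=\Div_x\Big(\frac{2\kappa_\perp}{3n}\nabla_xT\Big)+V(t,x,T)\cdot\nabla_xT
\]
with $V$ smooth. The maximum principle bounds $T$, so this scalar equation is uniformly parabolic, and it has a global smooth solution \cite[Chapter V]{LSU}. In the neutral case the mean of $T$ is conserved, and Poincar\'e's inequality gives exponential decay in $L^2$. Parabolic regularity on unit time intervals bounds all derivatives uniformly. We conclude by interpolation.
\end{proof}

From now on $(n,T)$ is this solution. Let
\[
\cT'g=R_sv\cdot\nabla_xg+R_{-s}E[M]\cdot\nabla_vg+R_{-s}E[g]\cdot\nabla_vM.
\]
The function $h_j$ does not appear in the solvability condition of order $j+1$. It is determined by the condition of order $j+2$, which is $\partial_t\Pi(Mh_j)+\Av\Pi\bar\cT_{j+1}=0$. In $\bar\cT_{j+1}$, any term whose arguments are independent of $s$ has zero average, and $\cG$ preserves independence of $s$. Hence $h_{j+1}$ and the products of $h_1$ with $h_j$ disappear. Using also $n[\hat g_1]=0$, we are left with the linear equation
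\begin{equation}\label{corr}
\partial_t\Pi(Mh_j)=\cA h_j+\sigma_j,
\end{equation}
where $\sigma_j$ is determined by $\bar g_0,\dots,\bar g_{j-1}$ and
\[
\cA h=\Av\Pi\Big\{\cT'\cG\big(\cT'(Mh)-L_{\hat g_1}(Mh)\big)-R_{-s}E[Mh]\cdot\nabla_v\hat g_1\Big\}.
\]
Note that $\sigma_1=\Av\Pi\cT'\cG(\partial_tM+\cT'\hat g_1-Q(\hat g_1,\hat g_1))=0$, since the argument of $\cG$ contains only the harmonics $0$ and $\pm2$.

We represent $h$ by its coordinates $y=(y_0,y')\in\R\times\R^4$ in the orthonormal basis of $L^2(M\dd v)$ obtained by normalizing $1$, $v_i$ and $|v|^2-3T$.

\begin{lemma}\label{Corrector}
For smooth data and sources, \eqref{corr} has a unique global smooth solution. In the neutral case, its $H^k(\T^2)$ norms grow at most polynomially in $t$ if those of the source do. If moreover the source vanishes and $y_0\equiv0$, then $y$ is bounded and $\nabla_xy=O(e^{-ct})$ in every $H^k$.
\end{lemma}

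\begin{proof}
The operator $\cG$ is local in $(t,x)$, and $E[\cdot]$ gains one derivative. So \eqref{corr} is a second order differential system with smooth coefficients, plus terms which are bounded on every $H^k$. For a plane vector $\xi\ne0$, put $M\varphi_h=\cG((R_sv\cdot\xi)Mh)$. The principal symbol is $-B_\xi$, where
\[
B_\xi(h,h')=\Av\int(R_sv\cdot\xi)\,h'\varphi_hM\dd v.
\]
We have $B_\xi(h,h)=-\Av\int\varphi_hL_M(M\varphi_h)\ge0$. If this vanishes, $\varphi_h$ is a collision invariant for all $s$, and so is $\partial_s\varphi_h=(R_sv\cdot\xi)h$. This forces $h$ to be constant in $v$.

For $h=1$, the function $\varphi_1=-\omega^{-1}\pp R_sv\cdot\xi$ is a collision invariant and $\partial_s\varphi_1=R_sv\cdot\xi$. Integrating by parts in $s$, we find
\[
B_\xi(1,h)=\Av\int hM\varphi_1\partial_s\varphi_1\dd v=0,\qquad B_\xi(h,1)=-\Av\int hM\varphi_1\partial_s\varphi_1\dd v=0.
\]
Thus the principal part acts only on $y'$, and it is strongly elliptic there. In the $H^k$ estimate, the first order term coupling $y_0$ with itself is a scalar transport term. Each of the other first order terms can be written with the extra derivative on $y'$. By G\aa rding's inequality, with $\sigma$ the source,
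\begin{equation}\label{Hk}
\frac{\mathrm d}{\mathrm dt}\|y\|_{H^k}^2+c\|\nabla_xy'\|_{H^k}^2\le C(t)\|y\|_{H^k}^2+C\|\sigma\|_{H^k}\|y\|_{H^k}.
\end{equation}
This gives uniqueness. It also gives existence, by adding a vanishing viscosity.

In the neutral case, the coefficients converge exponentially to those obtained for $M=M_\infty$ and $\hat g_1=0$. The limit operator $\cA_\infty=\Av\Pi\cT'\cG\cT'(M\,\cdot)$ is invariant under translations. Here $\cT'(Mh)=MR_sv\cdot\nabla_x(h+\Phi/T_\infty)$, where $E[Mh]=-\nabla_x\Phi$, and $\Phi$ is in the null direction of $B_\xi$. Put $g=\cG\cT'(Mh)$. Tested with $h$, the operator $\cA_\infty$ gives the contribution of $-B_\xi$, plus
\[
-\frac1{T_\infty}\Av\int R_sJ[Mh]\cdot E[g]\dd x=-\frac1{T_\infty}\Av\int\partial_sE[g]\cdot E[g]\dd x=0.
\]
We used here that $\partial_sn[g]=\Div_x(R_sJ[Mh])$. So $\cA_\infty$ contributes at most $-c\|\nabla_xy'\|_{H^k}^2$ to the $H^k$ estimate. Its difference with the true operator contributes at most $Ce^{-ct}(\|y\|_{H^k}^2+\|\nabla_xy'\|_{H^k}^2)$. Therefore \eqref{Hk} holds with $C(t)=Ce^{-ct}$, which proves the bounds on the growth.

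In the last case $y$ is bounded in every $H^k$, so it solves the limit equation with a source $O(e^{-ct})$. We differentiate this equation in $x$ and use Poincar\'e's inequality.
\end{proof}

\begin{pro}\label{Expansion}
The hierarchy \eqref{hier} has a solution $g_j=\bar g_j+\ell_j\in\cP+\cL$, with $\bar g_0=M$ and $n[g_0]=n$. At $t=s=0$ it satisfies $g_0=f_\ini$ and $g_j=0$ for $j\ge1$.

In the neutral case, the seminorms of $\bar g_j$ and $\ell_j$ grow at most polynomially in $t$, and those of $\bar g_0,\ell_0,\bar g_1$ are bounded. Moreover $n[\bar g_1]=0$, and both $\hat g_1$ and the gradient of the coordinates of $h_1$ are $O(e^{-ct})$.
\end{pro}

\begin{proof}
\emph{Step 1: The leading term.} Let $F(s,x,\cdot)$ solve the homogeneous Landau equation with datum $f_\ini(x,\cdot)$. By the scaling invariance of this equation,
\[
g_0=\varrho F(\varrho s,x,\lambda v),\qquad\lambda=(T_\ini/T)^{1/2},\qquad\varrho=\lambda^3n/n_\ini,
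\]
solves $\partial_sg_0=Q(g_0,g_0)$, and $\Pi g_0=\Pi M$. By Lemma \ref{Homog}, $\ell_0=g_0-M\in\cL$.

\emph{Step 2: Induction.} Suppose that $g_0,\dots,g_{j-1}$ are known, and that the solvability conditions hold up to order $j+1$. For $j=1$ this is Proposition \ref{Formal}. Then $S_j$ and $\hat g_j$ are known, $S_j-\bar S_j\in\cL$, and we must solve
\[
\partial_s\ell_j=L_{g_0}\ell_j+(S_j-\bar S_j)+L_{\ell_0}\bar g_j.
\]
By Lemma \ref{Relax}, the solution belongs to $\cL$ provided that
\begin{equation}\label{match}
\Pi\ell_j|_{s=0}=-\int_0^\infty\Pi(S_j-\bar S_j)\dd s.
\end{equation}
At $t=s=0$ we need $\ell_j=-\hat g_j-Mh_j$. Together with \eqref{match}, this determines $h_j$ at $t=0$. Lemma \ref{Corrector} provides $h_j$ for all $t$, so the condition of order $j+2$ holds. We then define $\ell_j|_{s=0}$ as $-\bar g_j|_{t=s=0}$, plus the combination of five fixed functions of $C_c^\infty(\R^3)$ which ensures \eqref{match}. This combination vanishes at $t=0$.

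In the neutral case, $M$ and $g_0$ are bounded with all their derivatives, uniformly in $t$. Polynomial growth is therefore preserved at each step.

\emph{Step 3: The first corrector in the neutral case.} The function $\hat g_1$ is linear in $\nabla_xT$, so it is $O(e^{-ct})$. Since $J[g_0]=0$, equation \eqref{hier} gives $\partial_sn[g_1]=0$. Hence $n[\bar g_1]=n[Mh_1]$ vanishes at $t=0$.

Put $J_2=R_sJ[\bar g_2]$ and $\mathbb P_1=\int R_sv\otimes R_sv\,\bar g_1\dd v$. The mass equation at order $3$ and the momentum equation at order $2$ give
\[
\partial_tn[\bar g_1]+\Div_x\Av J_2=0,\qquad\partial_sJ_2-\omega\pp J_2=-\Div_x\mathbb P_1+E[\bar g_1].
\]
The matrix $\mathbb P_1$ is scalar, because $\hat g_1$ is odd in $v$. So $\pp\!\Av J_2$ is a gradient, and $\Div_x\Av J_2=0$. Thus $n[\bar g_1]\equiv0$, and the last part of Lemma \ref{Corrector} applies to $h_1$.
\end{proof}

\section{Convergence results}

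Let $t_\eps=t_*$ in the setting of Theorem \ref{Second}. In the neutral case, let $t_\eps=C_*\ln(1/\eps)$, where $C_*$ is so large that the terms $O(e^{-ct})$ of Propositions \ref{Limit} and \ref{Expansion} are $O(\eps^2)$ for $t\ge t_\eps$. In both cases put $s_\eps=t_\eps/\eps^2$. For an integer $N$, define
\[
f^a(s,x,v)=\sum_{j=0}^{2N}\eps^jg_j(\eps^2s,s,x,R_{-s}v).
\]

\begin{pro}\label{Stab}
Let $N$ be large enough. For $\eps$ small, the solution of \eqref{VPLs} exists on $[0,s_\eps]$ and satisfies $(B_K)$ there, with $K$ independent of $\eps$. Moreover $|f-f^a|_{k,q}\le C_{k,q}\eps^{N-2}$ for all $k,q$.
\end{pro}

\begin{proof}
Put $M=M_{n,T}(\eps^2s,x,v)$, $E=E[M]$, $m=\jv^{-12}$ and $\delta=\eps^2+s^{-2}$. We use the notation $[\cdot]_\delta$, $P$ and $\cD_\delta$ of Appendix A. By Proposition \ref{Expansion}, $f^a(0)=f_\ini$. On $[0,s_\eps]$, $f^a$ is bounded in $\cS$ and $\mathrm{Res}=\cV_{f^a}f^a-Q(f^a,f^a)$ is $O(\eps^{2N})$ in $\cS$. There is also $K$, \emph{independent of $N$}, such that for $\eps\le\eps_0(N)$
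\begin{equation}\label{fa}
|f^a|_{1,6}\le\frac K2,\quad n[f^a]\ge\frac2K,\quad\|E[f^a]-E\|_{L^\infty}\le K\eps,\quad[f^a-M]_\delta\le K\sqrt\delta\ \ (s\ge1).
\end{equation}
Indeed, the periodic terms of order $j\ge2$ are $O(\eps^{7/4}M^{2/3})$. The layer terms are $O(s^{-2})$ in $\cS$, since their growth in $t\le s$ is absorbed by their decay in $s$. Below, $C_0$ and $c$ denote constants independent of $N$.

\emph{Step 1: The bootstrap.} Let $r=f-f^a$. Consider the largest interval $[0,s_1[\,\subset[0,s_\eps]$ on which $f$ exists, satisfies $(B_K)$, and $\|r\|_{0,0}\le\eps^N$. Since $s_\eps\le\eps^{-3}$, Proposition \ref{Subpol} applies. With \eqref{interp} it gives, for all $k,q$,
\begin{equation}\label{rsmall}
\|r\|_{k,q}\le C\eps^{N-1},\qquad|r|_{k,q}\le C\eps^{N-2}.
\end{equation}
So $(B_K)$ holds with a margin. By Theorem \ref{Local}, it suffices to show that $\|r\|_{0,0}\le\eps^N/2$.

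We have $\cV_fr=Q(f,r)+Q(r,f^a)-\eps E[r]\cdot\nabla_vf^a-\mathrm{Res}$. By \eqref{crude} and \eqref{lower}, $\|r\|_{0,6}\le C\eps^{2N}$ on any fixed interval $[0,s_0]$. We choose $s_0$, independent of $N$, so that $\delta$ is small enough for Lemma \ref{Coer} when $s\ge s_0$. For these times we write
\begin{equation}\label{req}
\cV_{f^a}r=L_{f^a}r-\eps E[r]\cdot\nabla_vf^a+\mathcal R,\qquad\mathcal R=Q(r,r)-\eps E[r]\cdot\nabla_vr-\mathrm{Res}.
\end{equation}
By \eqref{rsmall}, $\|\mathcal R\|_{0,6}\le C\eps^{2N-4}$.

\emph{Step 2: The modulated energy.} We define
\[
\gamma=\frac\eps\omega\pp v\cdot\Big(\nabla_x\ln M-\frac ET\Big),\qquad W=M(1+\gamma)+\delta m,\qquad h=\frac rW,\qquad\cE=\frac12\iint\frac{r^2}W.
\]
By Lemma \ref{Coer}, $W$ is comparable to $M+\delta m$. Hence the $L^2$ norms of $|Ph|$, of $r$, and of the moments of $r$ of order at most two are bounded by $C_0\sqrt\cE$. So is $\|E[r]\|_{H^1}$. The vector field in $\cV_{f^a}$ is divergence free, so that
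\[
\cE'=\iint h\,\cV_{f^a}r-\frac12\iint h^2\,\cV_{f^a}W.
\]
Put $\cD=\int\cD_\delta(h)\dd x$. Lemma \ref{Coer} and \eqref{fa} give $\iint hL_{f^a}r\le-c\cD+C_0\delta\cE$.

The polynomial $\gamma$ is chosen so that $\omega\pp v\cdot\nabla_v(M\gamma)=-\eps(v\cdot\nabla_x+E\cdot\nabla_v)M$. The terms of order $\eps$ in $\cV_{f^a}(M(1+\gamma))$ therefore cancel, and
\[
|\cV_{f^a}W|\le C_0\eps^2\jv^6M+\frac2s\,\delta m+C_0\eps\,\delta m\jv^{-1}.
\]
By \eqref{gauss}, the first term contributes at most $C_0\eps^2\cE+C_0\eps^{3/2}\cD$. The second contributes at most $C_0\cE/s$. The third contributes at most $C_0\eps^{1/2}\cD$ on the set $\jv\le\eps^{-1/4}$. On the complement it contributes $O(\eps^{4N})$, by \eqref{rsmall} with $q$ large. Finally $\iint h\mathcal R\le C\eps^{2N-5}\sqrt\cE$, because $W\ge\eps^2m/2$.

\emph{Step 3: The electric term.} We have $\nabla_vf^a=-vM/T+\nabla_v(f^a-M)$ and
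\[
\Big|\int v(W-M)h\dd v\Big|\le C_0\sqrt\delta\,\Big(\int Wh^2\dd v\Big)^{1/2}.
\]
Using \eqref{fa} and $\eps\le\sqrt\delta$, we get
\[
-\eps\iint hE[r]\cdot\nabla_vf^a\le\eps\int\frac{E[r]\cdot J[r]}T\dd x+C_0\delta\cE.
\]
The first term on the right is too large for the time scale $\eps^{-2}$, but it oscillates. The moments of \eqref{req} give
\begin{align*}
\partial_sE[r]&=-\eps\nabla_x\Delta_x^{-1}\Div_xJ[r]+E[\mathcal R],\\
\partial_sJ[r]&=\omega\pp J[r]-\eps\Div_x\int v\otimes v\,r\dd v+\eps\big(n[r]E[f^a]+n[f^a]E[r]\big)+J[\mathcal R].
\end{align*}
Let $\mathcal I=\frac\eps\omega\int T^{-1}E[r]\cdot\pp J[r]\dd x$, so that $|\mathcal I|\le C_0\eps\cE$. We differentiate $\mathcal I$, and we integrate the pressure term by parts onto $E[r]/T$. This gives
\[
\mathcal I'\le-\eps\int\frac{E[r]\cdot J[r]}T\dd x+C_0\eps^2\cE+C\eps^{2N-4}\sqrt\cE.
\]

\emph{Step 4: Conclusion.} For $\eps$ small, the sum $\tilde\cE=\cE+\mathcal I$ is comparable to $\cE$, and
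\[
\tilde\cE'\le C_0(\eps^2+s^{-1})\tilde\cE+C\eps^{4N-12},\qquad\tilde\cE(s_0)\le C\eps^{4N}.
\]
By Gronwall's lemma, $\tilde\cE\le C\eps^{4N-15}s_\eps^{C_0}e^{C_0t_\eps}\le C\eps^{4N-C_1}$, where $C_1$ is independent of $N$. If $N>C_1$, we obtain $\|r\|_{0,0}\le\eps^N/2$ for $\eps$ small.
\end{proof}

We fix such an $N\ge6$.

\begin{proof}[Proof of Theorem \ref{Second}]
The existence and the pointwise estimate follow from Propositions \ref{Limit}, \ref{Expansion} and \ref{Stab}. For $t$ bounded away from $0$ we have, in weighted supremum norms,
\[
f^\eps=M+\eps f_1+\eps Mh_1(R_{-s}v)+O(\eps^2).
\]
The heat flux vanishes at $M$, and its differential there is $g\mapsto T\int\beta g\dd v$. This differential vanishes on $M$ times a collision invariant, so the last assertion follows from \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
On $[0,t_\eps]$, the existence and the $L^2$ estimate follow from Propositions \ref{Expansion} and \ref{Stab}.

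\emph{Step 1: The entropy at time $s_\eps$.} By the same propositions and the choice of $C_*$, at $s=s_\eps$ we have
\[
f=M_\infty(1+\eps\bar h)+O(\eps^{7/4}M_\infty^{2/3})+O(\eps^4\jv^{-6}),
\]
where $\bar h$ is a collision invariant independent of $x$. In particular $E[f]=O(\eps^{7/4})$. The conservation laws of Proposition \ref{Cons} then show that the coefficients of $\eps\bar h$ are $O(\eps^{7/4})$. Thus $f-M_\infty=a_1+a_2$, with $a_1=O(\eps^{7/4}M_\infty^{2/3})$ and $a_2=O(\eps^4\jv^{-6})$. Distinguishing which of $|a_1|,|a_2|$ is larger, we get
\[
(\sqrt f-\sqrt{M_\infty})^2\le4a_1^2/M_\infty+2|a_2|.
\]
By \eqref{Hell}, $H(s_\eps)\le C\eps^{7/2}\le\eps^3$.

\emph{Step 2: Global existence.} Enlarge $K$ so that $M_\infty$ satisfies $(B_{K/2})$, and so that $f$ satisfies $(B_{K/2})$ on $[0,s_\eps]$. Let $[0,s_1[$ be the largest interval on which $f$ exists and satisfies $(C_K)$. Then $s_1>s_\eps$. By \eqref{interp}, \eqref{Hell} and Proposition \ref{Subpol}, for all $k,q$ and $\theta\in]0,1[$,
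\begin{equation}\label{final}
|f(s)-M_\infty|_{k,q}\le C\eps^{-1}\Lambda^\theta H(s)^{(1-\theta)/2},\qquad s<s_1.
\end{equation}
For $s_\eps\le s\le\eps^{-11}$ we have $H\le\eps^3$ and $\Lambda\le2\eps^{-12}$. For $\theta$ small, the right hand side of \eqref{final} is then at most $C\eps^{1/4}$.

For $s\ge\eps^{-11}$, Proposition \ref{Decay} with $p=9$ gives $H\le C\eps^{-55}s^{-9}\le Cs^{-4}$. The right hand side of \eqref{final} is then at most $Cs^{-3/2}$. The same bound holds for $\|E[f]\|_{L^\infty}$, whose integral over $[\eps^{-11},s_1[$ is therefore $O(\eps^{11/2})$.

For $\eps$ small, both parts of $(C_K)$ thus hold with a margin. Theorem \ref{Local} implies $s_1=\infty$.

\emph{Step 3: Asymptotic behavior.} For $t\ge t_\eps$, \eqref{Hell} gives $\|f^\eps-M_\infty\|_{L^2}\le C\eps^{3/2}$, while $\|M_{1,T(t)}-M_\infty\|_{L^2}\le C\eps^2$. This proves the estimate for all times. Finally, \eqref{final} and Proposition \ref{Decay} with $p$ arbitrary give the convergence in $\cS$.
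\end{proof}

\appendix
\section{The space homogeneous Landau equation}

Here $M=M_{n,T}$ with $(n,T)$ in a compact subset of $]0,\infty[^2$, and all integrals are over $v$. Let $P$ be the orthogonal projection of $L^2(M\dd v)$ onto the collision invariants. We write $|Ph|^2=\int(Ph)^2M$ and $\tilde h=h-Ph$. For a weight $w$, we set
\[
|h|_w^2=\int w\,\big(A_M\nabla h\cdot\nabla h+\jv^{-3}h^2\big).
\]
We use two facts from \cite{DL,Guo02}. The matrix $A_M$ has an eigenvalue of order $\jv^{-3}$ in the direction of $v$, and a double eigenvalue of order $\jv^{-1}$. Moreover
\begin{equation}\label{gap}
-\int hL_M(Mh)\ge c|\tilde h|_M^2.
\end{equation}
By \eqref{asym}, the first fact implies $A_{|g|}\le CA_M$ when $|g|\le\jv^{-6}$.

Fix $m=\jv^{-k}$ with $k\ge12$. For $0<\delta\le1$, define $W_0=M+\delta m$ and
\[
\cD_\delta(h)=|\tilde h|_M^2+\delta|h|_m^2,\qquad[g]_\delta=\sup_v\jv^6W_0^{-1/2}\big(|g|+|\nabla g|+|\nabla^2g|\big).
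\]
We have $|\tilde h|_{W_0}^2\le C(\cD_\delta(h)+\delta|Ph|^2)$. For every $p$ we also have $\jv^pM\le CM^{3/4}m^{1/4}\le C\delta^{-1/4}W_0$. Hence
\begin{equation}\label{gauss}
\int\jv^pM\,(h^2+|\nabla h|^2)\le C_p\big(|Ph|^2+\delta^{-1/4}\cD_\delta(h)\big).
\end{equation}

\begin{lemma}\label{Coer}
Let $[F-M]_\delta\le K\sqrt\delta$. Let $W=W_0+\gamma M$, where $\gamma$ is a polynomial of degree at most $3$ whose coefficients are bounded by $K\sqrt\delta$. If $\delta\le\delta_0(K,k)$, then $W_0/2\le W\le2W_0$ and
\[
\int hL_F(Wh)\le-c\,\cD_\delta(h)+C\delta|Ph|^2.
\]
\end{lemma}

\begin{proof}
The first claim holds because $|\gamma|M\le C\delta^{1/4}W_0$. Put $g=F-M$ and $\cD=\cD_\delta(h)$, and decompose
\[
L_F(Wh)=L_M(Mh)+\delta Q(M,mh)+\delta Q(g,mh)+\delta Q(mh,F)+L_M(\gamma Mh)+L_g((1+\gamma)Mh).
\]
The first term is estimated by \eqref{gap}. By \eqref{Qm} and \eqref{ident}, the second and third terms contribute at most
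\[
-c\delta|h|_m^2+C\delta|h|_M^2+C\delta^{3/2}|h|_m^2\le-c\delta|h|_m^2+C\sqrt\delta\,\cD+C\delta|Ph|^2.
\]
For all functions $\varphi,r,G$, formula \eqref{Qform} gives
\begin{equation}\label{nonloc}
\Big|\int\varphi\,Q(r,G)\Big|\le C[G]_\delta\|r\|_{L^1\cap L^2}|\varphi|_{W_0}.
\end{equation}
Since $\|mh\|_{L^1\cap L^2}\le C|h|_m$ and $[F]_\delta\le C$, the fourth term contributes at most $C\sqrt{\delta\cD}\,(\sqrt\cD+|Ph|)$.

The last two terms have the form $L_G(\pi Mh)$, where $\pi$ is a polynomial whose coefficients, multiplied by $[G]_\delta$, are $O(\sqrt\delta)$. They have zero moments, so we may test them with $\tilde h$ instead of $h$. We use \eqref{nonloc} for $Q(\pi Mh,G)$, and the divergence form for $Q(G,\pi Mh)$. By \eqref{gauss}, their contribution is at most
\[
C\sqrt\delta\,|\tilde h|_{W_0}\Big(\int\jv^{11}M(h^2+|\nabla h|^2)\Big)^{1/2}\le C\sqrt\delta\,\big(\sqrt\cD+\sqrt\delta|Ph|\big)\big(|Ph|+\delta^{-1/8}\sqrt\cD\big).
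\]
We conclude by Young's inequality.
\end{proof}

In the next lemmas $(t,x)$ are parameters. We use Section 2 for functions independent of $x$, with $\eps=1$ and $\omega=0$.

\begin{lemma}\label{Relax}
Let $F\ge0$, $F-M\in\cL$ and $n[F]=n$. Let $S\in\cL$, and let $\ell^0$ be a smooth function of $(t,x)$ with values in $\cS$, such that $\Pi\ell^0+\int_0^\infty\Pi S\dd s=0$. Then the solution of
\[
\partial_s\ell=L_F\ell+S,\qquad\ell|_{s=0}=\ell^0,
\]
belongs to $\cL$. Each of its seminorms is bounded by finitely many seminorms of $S$ and $\ell^0$, with constants depending only on the bounds for $M$ and $F-M$. The same holds for fixed values of the parameters.
\end{lemma}

\begin{proof}
Fix the parameters. The solution exists by iteration, as in Theorem \ref{Local}, and it is bounded in $\cS$ on bounded intervals. The moments $\Pi\ell(s)=-\int_s^\infty\Pi S$ decrease rapidly. Subtracting a combination of five fixed functions, we may assume that $\Pi\ell=0$.

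Fix $k\ge12$ and a small $\delta$, and write $\ell=W_0h$. The condition $\Pi\ell=0$ gives
\[
|Ph|\le C\delta\int\jv^2m|h|\le C\sqrt{\delta\,\cD_\delta(h)}.
\]
For $s$ large, Lemma \ref{Coer} applies with $\gamma=0$. Thus $Y_k=\int\ell^2/W_0$, which is equivalent to $\|\ell\|_{0,k/2}^2$, satisfies
\[
Y_k'+c\|\ell\|_{0,(k-3)/2}^2\le C\|S\|_{0,(k+3)/2}^2.
\]
All the weighted $L^2$ norms are therefore bounded. Splitting at $\jv^3=\sqrt s$, we deduce $Y_k'+cs^{-1/2}Y_k\le C_ps^{-p}$ for every $p$. So $Y_k$ decreases rapidly.

Next we apply \eqref{tame} with the source $S+Q(\ell,F)$. For $k\ge4$, \eqref{absorb} gives
\[
\dds\cE_k(\ell)+\cE_k(\ell)\le C\|\ell\|_{0,q_k}^2+C\|S\|_{k,0}^2.
\]
Hence the derivatives in $v$ decrease rapidly too, with any weight by \eqref{interp}. Those in $s$ are given by the equation. A derivative of $\ell$ with respect to a parameter solves a problem of the same kind, with source $\partial S+L_{\partial F}\ell$, and the condition on the moments is preserved. We conclude by induction, using difference quotients.
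\end{proof}

\begin{lemma}\label{Homog}
Assume H1, H2, H3. The solution of $\partial_sF=Q(F,F)$ with $F(0)=f_\ini$ is global, and $F-M_{n_\ini,T_\ini}\in\cL$.
\end{lemma}

\begin{proof}
Write $M=M_{n_\ini,T_\ini}$ and fix $x$. We use two published results.
\begin{itemize}
\item By \cite[Theorem 1.2]{GS}, a nonnegative datum bounded by a Maxwellian generates a unique global classical solution. It lies in the Schwartz class for $s>0$, and its Fisher information $\int|\nabla F|^2/F$ is nonincreasing.
\item By \cite[Theorem 2]{CDH}, if all the moments of the datum are finite, then $\int F\ln(F/M)\le C_p(1+s)^{-p}$ for every $p$. After normalization, $C_p$ depends only on $p$, on the initial entropy and on one initial moment.
\end{itemize}
For small times, $F$ is the solution of Theorem \ref{Local}. The Fisher information is bounded on bounded sets of nonnegative functions of $\cS$. By Sobolev's inequality, $\|F\|_{L^3}$ is therefore bounded uniformly in $(s,x)$. The symmetrized weak form of $Q$ gives
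\[
\dds\int\jv^qF\le C\iint\frac{F(v)F(v')}{|v-v'|}\jv^{q-2}\dd v'\dd v\le C\int\jv^{q-2}F,\qquad q\ge2.
\]
So the moments grow at most polynomially, and by H\"older's inequality so do the norms $\|F\|_{0,q}$.

Put $Y=\|F\|_{k+1,-3/2}$. Differentiating the equation in divergence form, we get
\[
\dds\|F\|_{k,0}^2+cY^2\le C\|F\|_{0,0}^2+C\sum_{j=1}^{k+1}\|\nabla^jA_F\|_{L^\infty}^2\|F\|_{k+1-j,3/2}^2.
\]
The Fourier transform of $a$ is $O(|\eta|^{-2})$, so $\|\nabla^jA_F\|_{L^\infty}\le C\|F\|_{j-1/4,0}$. By \eqref{interp}, each term of the sum is at most $Y^{2(k+3/4)/(k+1)}$ times a power of some norm $\|F\|_{0,q}$. The exponent of $Y$ is less than $2$, hence all the seminorms of $F$ grow at most polynomially. Now $\|F-M\|_{L^1}$ decreases faster than any power, by the Csisz\'ar-Kullback inequality. By interpolation, $F-M$ decreases rapidly in $\cS$, uniformly in $x$.

The dependence on $x$ is smooth, as one sees by applying Lemma \ref{Tame} to difference quotients. The function $\ell=\partial_x^\alpha(F-M)$ has zero moments and solves $\partial_s\ell=L_F\ell+S$, with
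\[
S=L_{F-M}\partial_x^\alpha M+\sum_{0<\alpha'<\alpha}\binom\alpha{\alpha'}\big\{Q(\partial_x^{\alpha'}F,\partial_x^{\alpha-\alpha'}F)-Q(\partial_x^{\alpha'}M,\partial_x^{\alpha-\alpha'}M)\big\}.
\]
We conclude by induction on $|\alpha|$, using Lemma \ref{Relax} for fixed $x$.
\end{proof}

\begin{lemma}\label{Periodic}
Let $S\in\cP$ with $\Av\Pi S=0$. There is a unique $g=\cG S\in\cP$ such that $\partial_sg-L_Mg=S$ and $\Av\Pi g=0$. Each seminorm of $g$ is bounded by finitely many seminorms of $S$.
\end{lemma}

\begin{proof}
Let $S^0=MP(S/M)$, and let $g^0$ be its primitive in $s$ with zero average. By Lemma \ref{Relax} with $F=M$,
\[
g(s)=g^0(s)+\int_0^\infty e^{\sigma L_M}(S-S^0)(s-\sigma)\dd\sigma
\]
is a periodic solution, smooth with values in $\cS$. The same lemma gives uniqueness.

It remains to prove the Gaussian decay. For every $\vartheta<1$,
\[
\partial_sg-A_M:\nabla^2g=S+A_g:\nabla^2M+16\pi Mg=O(\jv^{-1}M^\vartheta).
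\]
Since $A_Mv=-Tb_M$, \eqref{asym} gives, for $|v|$ large,
\[
-A_M:\nabla^2M^\vartheta=\Big(\frac{2n\vartheta(1-\vartheta)}{T|v|}+O(|v|^{-2})\Big)M^\vartheta\ge c\jv^{-1}M^\vartheta.
\]
Choose a large ball, and then a large constant $C$. The functions $CM^\vartheta\pm g$ are nonnegative on the ball and are strict supersolutions outside it. They are periodic in $s$ and tend to $0$ at infinity, so they have no negative minimum. Thus $|g|\le CM^\vartheta$. The derivatives of $g$ of every order are bounded. Interpolation on small balls of $(t,s,x,v)$ therefore gives the same decay for them, with any smaller $\vartheta$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AEP} L. Arkeryd, R. Esposito, M. Pulvirenti, The Boltzmann equation for weakly inhomogeneous data, Comm. Math. Phys. 111 (1987).
\bibitem{BMN} A. Babin, A. Mahalov, B. Nicolaenko, Global regularity of 3D rotating Navier-Stokes equations for resonant domains, Indiana Univ. Math. J. 48 (1999).
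\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.
\bibitem{BV} M. Bostan, A.-T. Vu, Asymptotic behavior of the two-dimensional Vlasov-Poisson-Fokker-Planck equation with a strong external magnetic field, arXiv preprint (2023).
\bibitem{Bou} F. Bouchut, Hypoelliptic regularity in kinetic equations, J. Math. Pures Appl. 81 (2002).
\bibitem{Bra} S. I. Braginskii, Transport processes in a plasma, Reviews of Plasma Physics 1 (1965).
\bibitem{Bre} Y. Brenier, Convergence of the Vlasov-Poisson system to the incompressible Euler equations, Comm. Partial Differential Equations 25 (2000).
\bibitem{Caf} R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem{CDH} K. Carrapatoso, L. Desvillettes, L. He, Estimates for the large time behavior of the Landau equation in the Coulomb case, Arch. Ration. Mech. Anal. 224 (2017); arXiv:1510.08704.
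\bibitem{CM} K. Carrapatoso, S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, Ann. PDE 3 (2017).
\bibitem{CLN} S. Chaturvedi, J. Luk, T. Nguyen, The Vlasov-Poisson-Landau system in the weakly collisional regime, J. Amer. Math. Soc. 36 (2023).
\bibitem{DL} P. Degond, M. Lemou, Dispersion relations for the linearized Fokker-Planck equation, Arch. Ration. Mech. Anal. 138 (1997).
\bibitem{Des} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, J. Funct. Anal. 269 (2015).
\bibitem{DV} L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, Invent. Math. 159 (2005).
\bibitem{DYY} R. Duan, D. Yang, H. Yu, Compressible fluid limit for smooth solutions to the Landau equation, arXiv:2207.01184.
\bibitem{FR} F. Filbet, L. M. Rodrigues, Asymptotics of the three-dimensional Vlasov equation in the large magnetic field limit, J. \'Ec. polytech. Math. 7 (2020).
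\bibitem{GSR} F. Golse, L. Saint-Raymond, The Vlasov-Poisson system with strong magnetic field, J. Math. Pures Appl. 78 (1999).
\bibitem{GS} N. Guillen, L. Silvestre, The Landau equation does not blow up, Acta Math. 234 (2025); arXiv:2311.09420.
\bibitem{Guo02} Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002).
\bibitem{Guo10} Y. Guo, Bounded solutions for the Boltzmann equation, Quart. Appl. Math. 68 (2010).
\bibitem{Guo12} Y. Guo, The Vlasov-Poisson-Landau system in a periodic box, J. Amer. Math. Soc. 25 (2012).
\bibitem{HS} C. Henderson, S. Snelson, $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation, Arch. Ration. Mech. Anal. 236 (2020).
\bibitem{Her} M. Herda, On massless electron limit for a multispecies kinetic system with external magnetic field, J. Differential Equations 260 (2016).
\bibitem{HR} M. Herda, L. M. Rodrigues, Anisotropic Boltzmann-Gibbs dynamics of strongly magnetized Vlasov-Fokker-Planck equations, Kinet. Relat. Models 12 (2019).
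\bibitem{Lac} M. Lachowicz, On the initial layer and the existence theorem for the nonlinear Boltzmann equation, Math. Methods Appl. Sci. 9 (1987).
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.
\bibitem{Luk} J. Luk, Stability of vacuum for the Landau equation with moderately soft potentials, Ann. PDE 5 (2019).
\bibitem{MB} A. Majda, A. Bertozzi, Vorticity and Incompressible Flow, Cambridge Univ. Press, 2002.
\bibitem{NP} C. Negulescu, S. Possanner, Closure of the strongly magnetized electron fluid equations in the adiabatic regime, Multiscale Model. Simul. 14 (2016).
\bibitem{OWX} Z. Ouyang, L. Wu, Q. Xiao, Hilbert expansion for Coulomb collisional kinetic models, arXiv:2207.00126.
\bibitem{SR} L. Saint-Raymond, Control of large velocities in the two-dimensional gyrokinetic approximation, J. Math. Pures Appl. 81 (2002).
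\bibitem{Sch} S. Schochet, Fast singular limits of hyperbolic PDEs, J. Differential Equations 114 (1994).
\bibitem{SS} L. Silvestre, S. Snelson, Solutions to the non-cutoff Boltzmann equation uniformly near a Maxwellian, Math. Eng. 5 (2023).
\bibitem{TV} G. Toscani, C. Villani, On the trend to equilibrium for some dissipative systems with slowly increasing a priori bounds, J. Stat. Phys. 98 (2000).
\end{thebibliography}

\end{document}
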